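\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{ques}[lemma]{Question}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\HH}{\mathcal{H}}

\title{Volumes of balls in universal covers and minimal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M^n,g)$ be a closed Riemannian manifold whose universal cover has unit balls of volume at most $V$. We prove that the minimal volume entropy of $M$ is at most $C(n,V)\Vol(M,g)^{1/n}$. If the unit balls of $M$ itself have small volume, then the minimal entropy is zero and $M$ is covered by $n$ virtually nilpotent open sets. So Gromov's isolation theorem holds with macroscopic scalar curvature in place of Ricci curvature.
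\end{abstract}

\maketitle

Let $(M^n,g)$ be a closed connected Riemannian manifold with $n\ge2$. For $x\in M$, let $v(x,r)$ be the volume of the ball of radius $r$ around a lift of $x$ to the universal cover $\tilde M$. The volume entropy of $g$ and the minimal entropy of $M$ are
$$\Ent(g)=\lim_{r\to\infty}\frac{\log v(x,r)}{r},\qquad \omega(M)=\inf_g\ \Ent(g)\Vol(M,g)^{1/n}.$$
An upper bound for $v(x,1)$ at every point is called a lower bound for the macroscopic scalar curvature at scale $1$. It is much weaker than a lower bound for the Ricci curvature.

For example, scale a closed hyperbolic surface by a small factor $t$, and take its product with a $2$-sphere of radius $e^{-1/t}$. Then $v(x,1)$ is tiny. But the entropy is $1/t$, and loops of length $\lesssim t$ generate a surface group. So a bound for $v(x,1)$ gives neither an entropy estimate nor a Margulis lemma for the metric $g$. We prove that the topological consequences of these two estimates survive.

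\begin{thm}\label{main}
For every $n\ge2$ and $\alpha>0$ there is a constant $C(n,\alpha)$ with the following property. If $V\ge1$ and $v(x,1)\le V$ for all $x\in M^n$, then
$$\omega(M)^n\le C(n,\alpha)\,V^\alpha\,\Vol(M,g).$$
\end{thm}

We call an open subset of $M$ virtually nilpotent if the fundamental group of each of its components has virtually nilpotent image in $\pi_1(M)$.

\begin{thm}\label{iso}
For every $n\ge2$ and $\alpha>0$ there is a constant $c(n,\alpha)>0$ with the following property. Suppose that $V\ge1$, that $v(x,1)\le V$ for all $x\in M^n$, and that every unit ball in $M$ has volume at most $c(n,\alpha)V^{-\alpha}$. Then $M$ is a union of $n$ virtually nilpotent open sets, and $\omega(M)=0$.
\end{thm}

Both theorems are modeled on results of Gromov \cite{Gr2}. He showed that the simplicial volume obeys $\|M\|\le C_n\omega(M)^n$. If $\Ric\ge-(n-1)$, then Bishop's inequality gives $\omega(M)^n\le(n-1)^n\Vol(M,g)$. His isolation theorem says that if, in addition, the unit balls of $M$ have small volume, then $M$ has an amenable cover of multiplicity at most $n$, and $\|M\|=0$.

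The problem of replacing the Ricci bound by a bound on $v(x,1)$ goes back to Guth \cite{Gu1}, who treated manifolds that carry a hyperbolic metric. Sabourau \cite{S} obtained estimates at all radii for metrics of small volume on manifolds that carry a negatively curved metric. For general manifolds, the main result has been the following.

\begin{thm}\label{bs} (Braun and Sauer, \cite{BrS})
If $v(x,1)\le V$ for all $x$, then $\|M\|\le C(n,V)\Vol(M,g)$.
\end{thm}

Alpert \cite{A} gave another proof, with a constant linear in $V$. These proofs work with an auxiliary action of $\pi_1(M)$ on a Cantor set, and they do not produce a new metric or a cover of $M$. As far as we know, the entropy estimate and the isolation theorem had remained open in this setting. Theorem \ref{main} implies Theorem \ref{bs}, with a constant that grows more slowly than any power of $V$. Theorem \ref{iso} adds information even about simplicial volume. Theorem \ref{bs} only shows that $\|M\|$ is small, and in every dimension $n\ge4$ there are manifolds with arbitrarily small positive simplicial volume \cite{HL}.

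Here is a consequence in which no constant depends on the topology of $M$.

\begin{corollary}
For every $n\ge2$ and $q\ge1$ there is a radius $R(n,q)$ with the following property. Suppose that $\omega(M^n)>0$, for instance that $\|M\|>0$. For every metric of volume $1$ on $M$ and every $R\ge R(n,q)$, the universal cover contains a ball of radius $R$ with volume at least $R^q$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{iso} to $R^{-2}g$, with $\alpha=n/2q$ and $V=\max\{1,R^{-n}\max_xv(x,R)\}$. Its conclusion fails, so $R^{-n}>cV^{-\alpha}$. Hence $V>c^{1/\alpha}R^{2q}\ge R^q$ when $R$ is large.
\end{proof}

\subsection{A cutting lemma with volume control}

Guth \cite{Gu2} proved that a manifold whose unit balls have small volume has a cover of multiplicity at most $n$ by sets of bounded diameter. A version in which the radius varies from point to point appears in \cite{LLNR}. We need a refinement which allows some balls to have large volume, and which controls the derivatives of the cover on a prescribed region.

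Given an open cover of $M$, we call a set \emph{small} if it lies in a member of the cover.

\begin{lemma}\label{cut} (Cutting lemma)
There are constants $\epsilon_n>0$ and $C_n$ with the following property. Fix an open cover of a closed Riemannian manifold $M^n$. Let $\rho:M\to(0,1]$ be a function with $\inf\rho>0$ such that every ball $B(x,\rho(x))$ is small, and put
$$H=\{x:\ \Vol B(x,\rho(x))>\epsilon_n\rho(x)^n\}.$$
Let $m\ge0$ and $A\ge2$. Let $f_1,\dots,f_m$ be $1$-Lipschitz functions such that each set $\{f_i<1\}$ is small and has volume at most $A$. Put $E=\bigcup_i\{f_i\le1/2\}$.

Then there are smooth functions $\phi_0,\dots,\phi_{n+1}:M\to[0,1]$, with $\phi_0=1$ and $\phi_{n+1}=0$, that obey the following conditions.

1. Every component of each set $O_j=\{\phi_j>\phi_{j+1}\}$, $0\le j\le n$, is small.

2. The function $\phi_n$ is supported in the $1$-neighborhood of $H$.

3. $\int_E\prod_{j=1}^n(1+|\nabla\phi_j|)\le C_n(\log A)^n\,(m+\Vol M)$.
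\end{lemma}

The sets $O_j$ cover $M$, because at each point some difference $\phi_j-\phi_{j+1}$ is at least $\frac1{n+1}$. The new part of the lemma is condition 3. The proof uses the nearly minimal separating sets of Papasoglu \cite{P}; see also Nabutovsky \cite{N}. The logarithm comes from the region growing argument of Leighton and Rao \cite{LR}.

\subsection{Background on collapsing and entropy}

Suppose that $\pi$ maps $M$ to an $(n-1)$-dimensional polyhedron, and that the fundamental groups of the fibers have images of polynomial growth in $\pi_1(M)$. Babenko and Sabourau \cite{BaS} showed that $\omega(M)=0$ in this case. One stretches the polyhedron by a large factor $\Lambda$ and shrinks the fibers by a power of $\Lambda$, so that the volume tends to zero. A path of length about $\Lambda$ stays near one fiber, so it has only polynomially many places to go. Hence the entropy stays bounded.

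Groups of polynomial growth come from doubling, as in the generalized Margulis lemma of Breuillard, Green and Tao \cite{BGT}. We have no doubling at any fixed scale. But each point has a scale of its own at which volume is doubling, as for the good balls of \cite{Gr3} and \cite{Gu1}. When this scale is small, the ball has much less than Euclidean volume. This leads to Theorem \ref{iso}.

For Theorem \ref{main} we keep the given metric near the thick part of $M$ and collapse the rest. The difficulty is the region in between. It may contain any number of thin pieces at arbitrarily small scales, and stretching them could cost an arbitrary amount of volume. Condition 3 bounds this cost.

\subsection{Outline of the paper}

Section 1 derives both theorems from the cutting lemma and a lemma about good balls. We prove the lemma about good balls in Section 2. Section 3 gives the estimates for separating sets, and Section 4 uses them to prove the cutting lemma. Section 5 lists two questions.

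\section{The proof of the main theorems}

Fix an integer $D>n$ with $n/(D-n)<\alpha$. In this section, $C$ and the implicit constants in $\lesssim$ depend only on $n$ and $D$. We write $\Gamma$ for the deck group of $\tilde M$, and we put $L=\log(2V)$.

\begin{lemma}\label{good} (Good ball lemma)
There is a constant $d=d(D)$ with the following property. Suppose that $v(x,1)\le V$. Then there is a radius $r=r(x)\le1/1000$ such that the following holds for every lift $\tilde x$ of $x$ and every $l\ge1$, where
$$S=\{\gamma\in\Gamma:\ d(\tilde x,\gamma\tilde x)\le100r\}.$$

1. $v(x,r)\lesssim Vr^D$.

2. $|S^l|\lesssim l^d|S|$, and $S^l\tilde x$ is covered by $\lesssim l^d$ closed balls of radius $200r$.

3. Suppose that a path in $\tilde M$ has length at most $lr$, starts in $B(\tilde x,40r)$, and projects into $B(x,40r)$. Then it ends within distance $40r$ of $S^l\tilde x$.

4. The ball $B(x,40r)\subset M$ is virtually nilpotent.
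\end{lemma}

By compactness, $v(x,r)/r^n$ has a positive lower bound for $x\in M$ and $r\le1$. So part 1 implies that $\inf_xr(x)>0$.

\subsection*{The cover}

Let $s=c_1V^{-1/(D-n)}$. By part 1 of Lemma \ref{good}, we can choose $c_1=c_1(n,D)\le1/2$ so that
\begin{equation}\label{thin}
r(x)\le s\quad\Longrightarrow\quad v(x,r(x))\le\epsilon_nr(x)^n.
\end{equation}
From now on, distances and volumes refer to $g_1=s^{-2}g$ unless we say otherwise. Put
$$R(x)=r(x)/s,\qquad\rho(x)=\min\{R(x),1\},\qquad A=Vs^{-n}.$$
Every ball of radius $1/s$, in $\tilde M$ or in $M$, has volume at most $A$. Also $1000R(x)\le1/s$ and $\log A\lesssim L$.

Define $H$ as in the cutting lemma. By (\ref{thin}), every $x\in H$ has $R(x)>1$, and therefore $\Vol B(x,1)>\epsilon_n$. Let $P$ be a maximal $2$-separated subset of $H$. Then
$$|P|\le\Vol(M,g_1)/\epsilon_n.$$
Let $u$ be the distance to $P$, with $u=\infty$ if $P$ is empty. For $p\in P$ and $a\in\{0,1,\dots,7\}$, consider the $1$-Lipschitz function
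$$f_{p,a}(x)=\max\{d(p,x)-a,\ a-u(x)\}.$$
On the set $\{f_{p,a}<1\}$ we have $a-1<u\le d(p,\cdot)<a+1$. So this set lies in $B(p,8)$ and has volume at most $A$. If $u(x)\le7$, then $f_{p,a}(x)\le1/2$, where $p$ is a nearest point of $P$ and $a$ is a nearest integer to $u(x)$.

Our open cover consists of all the balls $B(x,\rho(x))$ and all the sets $\{f_{p,a}<1\}$. Every small set has the following properties.

\begin{itemize}
\item It has diameter at most $16$.
\item It lies in a ball $B(x,40R(x))$.
\item If $P$ is not empty, any two values of $u$ on it differ by less than $2$.
\end{itemize}

Apply the cutting lemma with the $8|P|$ functions $f_{p,a}$. We get functions $\phi_j$ and sets $O_j$. Each $O_j$ is virtually nilpotent, by part 4 of Lemma \ref{good}. The function $\phi_n$ is supported in $\{u\le3\}$, and
\begin{equation}\label{mixed}
\int_{\{u\le7\}}\prod_{j=1}^n(1+|\nabla\phi_j|)\lesssim L^n\Vol(M,g_1).
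\end{equation}

\subsection*{The new metric}

Fix a smooth function $\beta:\mathbb R\to[0,1]$ which is $0$ on $(-\infty,\frac1{2n+2}]$ and $1$ on $[\frac1{n+1},\infty)$. Let $a_j$ be $1$ on each component of $O_j$ that lies in $\{u\ge5\}$, and $0$ elsewhere. Put
$$\sigma=\sum_{j=0}^na_j\,\beta(\phi_j-\phi_{j+1}).$$
This function is smooth, since $a_j$ is locally constant on $O_j$ and $\beta(\phi_j-\phi_{j+1})$ has compact support in $O_j$. If $u(x)<5$, then $\sigma(x)=0$. If $u(x)\ge7$, then every small set containing $x$ lies in $\{u\ge5\}$, and so $\sigma(x)\ge1$.

Let $\Lambda=2^{k_0}$ be a large power of $2$. Define $\lambda:M\to[1,\Lambda]$ by
$$\lambda^{-1}=1-(1-\Lambda^{-1})\beta(\sigma).$$
Then $\lambda=1$ on $\{u<5\}$ and $\lambda=\Lambda$ on $\{u\ge7\}$. The new smooth metric is
$$g_\Lambda=\lambda^{-4n}g_1+\lambda^2\sum_{j=1}^nd\phi_j^2+d\lambda^2.$$
We write $C_*$ for constants that may depend on $(M,g)$ and on all the choices above, but not on $\Lambda$.

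\begin{lemma}\label{vol}
$\limsup_{\Lambda\to\infty}\Vol(M,g_\Lambda)\lesssim L^n\Vol(M,g_1)$. If $P$ is empty, then the limit is zero.
\end{lemma}

\begin{proof}
As quadratic forms, $d\lambda^2\lesssim\lambda^4d\sigma^2\lesssim\lambda^4\sum d\phi_j^2$. So $g_\Lambda\lesssim\lambda^{-4n}g_1+\lambda^4\sum d\phi_j^2$. By the Cauchy--Binet formula, the ratio of the volume elements of $g_\Lambda$ and $g_1$ is
$$\lesssim\sum_{J\subset\{1,\dots,n\}}\lambda^{-2n(n-|J|)+2|J|}\prod_{j\in J}|\nabla\phi_j|.$$
If $|J|\le n-1$, the exponent of $\lambda$ is at most $-2$. The term with $|J|=n$ is supported in $\{u\le3\}$, where $\lambda=1$. So the ratio is $\lesssim\lambda^{-2}\prod_j(1+|\nabla\phi_j|)$. The integral over $\{u\le7\}$ is controlled by (\ref{mixed}), and this set is empty if $P$ is empty. The integral over the rest of $M$ is at most $C_*\Lambda^{-2}$.
\end{proof}

\begin{lemma}\label{ent}
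If $\Lambda$ is sufficiently large, then $\Ent(g_\Lambda)\lesssim L$.
\end{lemma}

\begin{proof}
We lift all functions to $\tilde M$. Let $\kappa=\frac1{10(n+1)}$. A \emph{step} is a path in $\tilde M$ whose $g_\Lambda$-length is at most $\kappa\lambda_0$, where $\lambda_0$ is the value of $\lambda$ at its initial point.

Since $g_\Lambda\ge d\lambda^2$, we have $\lambda_0/2\le\lambda\le2\lambda_0$ along a step. So its $g_1$-length is at most $(2\lambda_0)^{2n+1}$, and each $\phi_j$ changes along it by at most $2\kappa$. Some difference $\phi_j-\phi_{j+1}$ is at least $\frac1{n+1}$ at the initial point, and this difference remains positive. Therefore the projection of a step lies in one component of some $O_j$, which is a small set.

Next we give each point of $\tilde M$ a label. Fix $o\in\tilde M$. Let $Q$ be a maximal $2$-separated subset of the preimage of $P$. The unit balls around the points of $Q$ are disjoint, and each has volume at least $\epsilon_n$. If $\lambda(y)<\Lambda$, then $u(y)<7$, and we choose a point of $Q$ within distance $9$ of $y$ as the \emph{marker} of $y$. If $\lambda(y)=\Lambda$, the marker is a nearest point of $\Gamma o$. The \emph{label} of $y$ is the pair $(q,k)$, where $q$ is its marker and $k=\lfloor\log_2\lambda(y)\rfloor$. One label is a \emph{successor} of another if some step goes from a point with the second label to a point with the first.

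We claim that for large $\Lambda$,
\begin{equation}\label{succ}
\text{a label $(q,k)$ has at most $\exp(C_0L2^k)$ successors,}
\end{equation}
where $C_0=C_0(n,D)$. A step changes $k$ by at most $1$, so we only need to count the final markers.

Suppose first that $k\le k_0-2$. Then $\lambda<\Lambda$ at both ends of the step, so both markers lie in $Q$. Let $p\in P$ be the image of $q$, and let $R=R(p)>1$. The step starts within distance $9$ of $q$, and its projection has diameter at most $16$. So part 3 of Lemma \ref{good} applies at $\tilde x=q$, with $l=2^{(2n+1)(k+2)}$. The final marker lies within $49R$ of $S^lq$. By part 2, it lies in one of $\lesssim l^d$ balls of radius $249R$, which depend only on $(q,k)$. Since $250R\le1/s$, each of these balls contains at most $A/\epsilon_n$ points of $Q$. So there are $\lesssim A2^{Ck}$ successors, which gives (\ref{succ}).

Suppose now that $k\ge k_0-1$. The step projects into some ball $B(x,40R(x))$. Choose a lift $\tilde x$ at distance less than $40R(x)$ from the initial point, and let $S$ be the corresponding set in Lemma \ref{good}. We have $d(\tilde x,q)\le C_*$, so the elements of $S$ move $q$ by at most $C_*$. Given $q$, there are therefore at most $C_*$ possibilities for $S$, and $|S|\le C_*$. Since $\inf R>0$, part 3 applies with $l\le C_*\Lambda^{2n+1}$. The final marker lies within $C_*$ of $S^lq$. A ball of bounded radius contains boundedly many points of $Q\cup\Gamma o$, and $|S^l|\le C_*l^d$. So there are at most $C_*\Lambda^{(2n+1)d}$ successors. Since $2^k\ge\Lambda/2$, this gives (\ref{succ}) once $\Lambda$ is large.

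Finally, let $\gamma\in\Gamma$. Divide a minimizing $g_\Lambda$-geodesic from $o$ to $\gamma o$ into $t\ge1$ steps, all of maximal length except possibly the last. The division points have labels $(q_0,k_0'),\dots,(q_t,k_t')$, and
$$d_{g_\Lambda}(o,\gamma o)\ge\kappa\sum_{i<t}2^{k_i'}-\kappa\Lambda.$$
The first label is fixed. The last one determines $\gamma$ up to $C_*$ possibilities. Let $b=(C_0L+1)/\kappa$. By (\ref{succ}) and induction on $t$, the sum of $\prod_{i<t}\exp(-b\kappa2^{k_i'})$ over all sequences of $t$ successors is at most $e^{-t}$. Hence
$$\sum_{\gamma\in\Gamma}\exp\big(-b\,d_{g_\Lambda}(o,\gamma o)\big)\le C_*e^{b\kappa\Lambda}\sum_{t\ge1}e^{-t}<\infty.$$
The entropy is the critical exponent of this series, so $\Ent(g_\Lambda)\le b\lesssim L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{vol} and \ref{ent},
$$\omega(M)^n\lesssim L^{2n}\Vol(M,g_1)\lesssim L^{2n}V^{n/(D-n)}\Vol(M,g).$$
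Since $n/(D-n)<\alpha$, the right side is at most $C(n,\alpha)V^\alpha\Vol(M,g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
Take $c(n,\alpha)=\epsilon_nc_1^n$. Then every unit ball of $(M,g)$ has $g$-volume at most $\epsilon_ns^n$. So every unit ball of $(M,g_1)$ has volume at most $\epsilon_n$, and $H$ is empty. Hence $\phi_n=0$, and the virtually nilpotent sets $O_0,\dots,O_{n-1}$ cover $M$. Since $P$ is empty, Lemmas \ref{vol} and \ref{ent} give $\omega(M)=0$.
\end{proof}

\section{Proof of the good ball lemma}

We use the following theorem, which rests on the structure theory of approximate groups in \cite{BGT}.

\begin{thm}\label{bt} (Breuillard and Tointon, \cite{BT}, Theorem 1.1)
For every $K$ there are constants $m_0$ and $K'$ with the following property. Let $S$ be a finite symmetric subset of a group, containing the identity. If $|S^{3m}|\le K|S^m|$ for one integer $m\ge m_0$, then $|S^{2l}|\le K'|S^l|$ for every $l\ge m$.
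\end{thm}

\begin{proof}[Proof of Lemma \ref{good}]
Take $K=1800^D$. Choose an integer $q\ge1$ with $3^q\ge m_0(K)$, and put $N=200\cdot9^q$.

Consider the radii $N^{-1},N^{-2},\dots$ in order. Let $r$ be the first one such that
\begin{equation}\label{doub}
v(x,Nr)\le N^Dv(x,r).
\end{equation}
There is such a radius, because $v(x,Nr)/v(x,r)\to N^n$ as $r\to0$. Since (\ref{doub}) fails for all the earlier radii, $v(x,Nr)\le V(Nr)^D$. This proves part 1.

For $z\in\tilde M$, let $n_t(z)$ be the number of $\gamma\in\Gamma$ with $\gamma z\in B(\tilde x,t)$. This function descends to $M$, and its integral over $M$ is $v(x,t)$. By (\ref{doub}), there is a point $z$ with $n_r(z)>0$ and $n_{Nr}(z)\le N^Dn_r(z)$. After moving $z$ by a deck transformation, we may assume that $z\in B(\tilde x,r)$.

If $\gamma z\in B(\tilde x,r)$, then $d(\tilde x,\gamma\tilde x)<2r$. So $n_r(z)\le|S|$. If $\gamma\in S^{9^q}$, then $d(\tilde x,\gamma z)<Nr/2+r\le Nr$. Therefore
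$$|S^{9^q}|\le n_{Nr}(z)\le N^D|S|.$$
The product of the $q$ ratios $|S^{3^{i+1}}|/|S^{3^i}|$, $q\le i<2q$, is at most $N^D\le K^q$. So $|S^{3m}|\le K|S^m|$ for some $m$ between $3^q$ and $9^q$. Given $l\ge1$, let $t=\lceil\log_2l\rceil$. Theorem \ref{bt} gives
$$|S^l|\le|S^{2^tm}|\le(K')^t|S^m|\le K'N^Dl^d|S|,\qquad d=\log_2K'.$$
Choose a maximal set $T\subset S^l$ for which the translates $\gamma S$, $\gamma\in T$, are disjoint. Then $|T|\le|S^{l+1}|/|S|\lesssim l^d$ and $S^l\subset TS^2$. So $S^l\tilde x$ lies within distance $200r$ of $T\tilde x$. This proves part 2.

For part 3, divide the path into $l$ arcs of length at most $r$, with endpoints $y_0,\dots,y_l$. Choose $\gamma_i\in\Gamma$ with $d(y_i,\gamma_i\tilde x)<40r$ and $\gamma_0=1$. Then $d(\gamma_i\tilde x,\gamma_{i+1}\tilde x)\le81r$, so $\gamma_i^{-1}\gamma_{i+1}\in S$. Hence $\gamma_l\in S^l$.

If the path runs from $\tilde x$ to $\gamma\tilde x$, we may take $\gamma_l=\gamma$. So the image of $\pi_1(B(x,40r))$ lies in the group generated by $S$. This group has polynomial growth by part 2, so it is virtually nilpotent by Gromov's theorem \cite{Gr1}. This proves part 4.
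\end{proof}

\section{Nearly minimal walls}

In the next two sections, implicit constants depend only on $n$. We write $N_\eta(W)$ for the open $\eta$-neighborhood of $W$, and $\HH^k$ for Hausdorff measure.

Fix an open cover of $M$, an integer $1\le k\le n$, a compact set $Z\subset M$, and a finite Borel measure $\mu\ge\HH^k|_Z$. A \emph{cut} for $(Z,\mu)$ is a compact set $W\subset M$ together with a finite measure $\nu$ on $W$, such that $\nu\ge\HH^{k-1}|_{Z\cap W}$ and
\begin{equation}\label{mink}
\limsup_{\eta\to0}\frac1\eta\int_{N_\eta(W)}G\,d\mu\le2\int G\,d\nu\qquad\text{for every continuous }G\ge0.
\end{equation}
The first condition will detect isolated points. The second will control gradients of cutoff functions.

A finite union of cuts, with the sum of their measures, is a cut. If $F$ is closed, then $(W\cap F,\nu|_F)$ is also a cut. To see this, apply (\ref{mink}) to $\chi G$, where $\chi$ is continuous and equal to $1$ near $W\cap F$, and let $\chi$ decrease to the characteristic function of $W\cap F$.

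\begin{lemma}\label{slice}
Let $f$ be $1$-Lipschitz. For almost every $t$, there is a measure $\nu_t$ that makes $\{f=t\}$ a cut. For every closed set $F$ and all $a<b$, the upper integral of $\nu_t(F)$ obeys
$$\int_a^b\nu_t(F)\,dt\lesssim\mu(F\cap\{a<f<b\}).$$
\end{lemma}

\begin{proof}
Let $G$ range over a countable dense set of nonnegative continuous functions, including $1$. For almost every $t$, all the measures $f_*(G\mu)$ on $\mathbb R$ have a finite derivative at $t$. For such $t$, the measures $(2\eta)^{-1}\mu|_{\{|f-t|<\eta\}}$ converge weakly as $\eta\to0$. The limit is a measure $\mu_t$ on $\{f=t\}$. Since $N_\eta(\{f=t\})\subset\{|f-t|<\eta\}$, it satisfies (\ref{mink}).

For any continuous $G\ge0$, the function $t\mapsto\int G\,d\mu_t$ is the derivative of $f_*(G\mu)$ almost everywhere. So its integral over $(a,b)$ is at most $\int_{\{a<f<b\}}G\,d\mu$. Letting $G$ decrease to the characteristic function of $F$, we get the required bound for $\mu_t(F)$.

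Put $\nu_t=\mu_t+\HH^{k-1}|_{Z\cap\{f=t\}}$. Eilenberg's coarea inequality (\cite{F}, 2.10.25) bounds the contribution of the second term by a constant times $\HH^k(Z\cap F\cap\{a<f<b\})$. It also shows that this term is finite for almost every $t$.
\end{proof}

A cut $(W,\nu)$ is a \emph{wall} if every component of $M\setminus W$ is small. Walls exist: cover $M$ by finitely many small balls with generic radii, and take the union of the corresponding distance spheres. A wall is \emph{$\delta$-minimal} if $\nu(M)$ is within $\delta$ of the infimum over all walls.

\begin{lemma}\label{wall}
Let $(W,\nu)$ be a $\delta$-minimal wall. Let $a<b$, and let $f_1,\dots,f_m$ be $1$-Lipschitz functions such that each set $\{f_i<b\}$ is small. Put $f=\min_if_i$.

1. For each $i$, $\ \nu\{f_i\le a\}\lesssim(b-a)^{-1}\mu\{f_i<b\}+\delta$.

2. If $\ell\ge1$ is an integer and $1+\mu\{f_i<b\}\le2^\ell$ for each $i$, then
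$$\nu\{f\le a\}\lesssim\frac\ell{b-a}\big(m+\mu\{f<b\}\big)+\delta.$$
\end{lemma}

\begin{proof}
Choose values $t_i\in(a,b)$ for which Lemma \ref{slice} gives cuts $(\{f_i=t_i\},\nu_i)$. Let $F_i$ be the closed set where $f_j\ge t_j$ for all $j<i$. In particular, $F_1=M$. Consider the cut
$$W'=(W\cap F_{m+1})\cup\bigcup_{i=1}^m\big(\{f_i=t_i\}\cap F_i\big).$$
A connected subset of $F_i\setminus W'$ lies either in $\{f_i<t_i\}$ or in $F_{i+1}$. So a connected subset of $M\setminus W'$ lies either in one of the small sets $\{f_i<t_i\}$ or in $F_{m+1}\setminus W$. Hence $W'$ is a wall. Comparing the masses of the two walls, we get
\begin{equation}\label{comp}
\nu\{f\le a\}\le\nu(M\setminus F_{m+1})\le\sum_{i=1}^m\nu_i(F_i)+\delta.
\end{equation}
Part 1 follows from (\ref{comp}) and Lemma \ref{slice}, applied to a single function.

For part 2, we choose the values $t_i$ in order. Suppose that $F_i$ has been defined, and put
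$$w_i(t)=1+\mu(F_i\cap\{f_i<t\}).$$
On $[a,b]$, this function is nondecreasing with values in $[1,2^\ell]$. Divide $[a,b]$ into $\ell$ equal intervals. One of them, $[t',t'']$, has $w_i(t'')\le2w_i(t')$. Then $\mu(F_i\cap\{t'<f_i<t''\})\le w_i(t')$. By Lemma \ref{slice}, we can choose $t_i\in(t',t'')$ with
$$\nu_i(F_i)\lesssim\frac\ell{b-a}\,w_i(t_i).$$
The sets $F_i\cap\{f_i<t_i\}$ are disjoint subsets of $\{f<b\}$. So $\sum_iw_i(t_i)\le m+\mu\{f<b\}$, and (\ref{comp}) gives part 2.
\end{proof}

\section{Proof of the cutting lemma}

Let $Z_0=M$, and let $\mu_0=\HH^n$ be the volume measure. For $j=1,\dots,n$, let $(W_j,\mu_j)$ be a $\delta$-minimal wall for $(Z_{j-1},\mu_{j-1})$ with $k=n-j+1$, and put $Z_j=Z_{j-1}\cap W_j$. The definition of a cut gives $\mu_j\ge\HH^{n-j}|_{Z_j}$, so the induction can continue. The set $Z_n$ is finite, and each of its points has $\mu_n$-mass at least $1$. Let $W_{n+1}$ be a finite union of distance spheres which misses $Z_n$ and has small complementary components. Put $Z_{n+1}=\emptyset$.

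We first check that $Z_n\subset H$. Fix $x$, and divide $[0,\rho(x)]$ into $n$ equal intervals. Apply part 1 of Lemma \ref{wall} to the function $d(x,\cdot)$, once for each wall. Since $\rho\le1$, we get
$$\mu_n\{x\}\le C_n'\,\rho(x)^{-n}\big(\Vol B(x,\rho(x))+\delta\big),$$
where $C_n'\ge1$. Define $\epsilon_n=1/(4C_n')$, and take $\delta=\epsilon_n(\inf\rho)^n$. If $x\notin H$, then $\mu_n\{x\}\le1/2$, so $x\notin Z_n$.

Next we estimate the measures near $E$. If $m=0$, then condition 3 is vacuous, and we take $G=0$ below. Otherwise, put $f=\min_if_i$. Repeated use of part 1 of Lemma \ref{wall}, on subintervals of $[3/4,1]$, gives $\mu_j\{f_i<3/4\}\lesssim A$ for all $i$ and $j$. So part 2 applies on subintervals of $[5/8,3/4]$, with $\ell\lesssim\log A$. Using it repeatedly, we get
\begin{equation}\label{near}
\mu_j\{f\le5/8\}\lesssim(\log A)^n(m+\Vol M),\qquad0\le j\le n.
\end{equation}
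Choose a continuous function $G:M\to[0,1]$ which is $1$ on $E$ and vanishes outside $\{f\le5/8\}$.

Now we define the functions $\phi_1,\dots,\phi_n$, in terms of widths $\eta_1,\dots,\eta_n\in(0,1)$. Let $\phi_j:M\to[0,1]$ be a smooth function which is $1$ on $N_{\eta_j/3}(Z_j)$, is supported in $N_{\eta_j}(Z_j)$, and has $|\nabla\phi_j|\le4/\eta_j$. Condition 2 holds because $Z_n\subset H$.

If $1\le i\le j$, then $Z_j\subset W_i$. So (\ref{mink}) shows that for every continuous $G'\ge0$,
\begin{equation}\label{lim}
\limsup_{\eta_j\to0}\int G'\,|\nabla\phi_j|\,d\mu_{i-1}\le8\int G'\,d\mu_i.
\end{equation}
Let $J=\{j_1<\dots<j_p\}\subset\{1,\dots,n\}$. Since $j_i\ge i$, we can apply (\ref{lim}) with $j=j_i$ for $i=1,\dots,p$ in turn. At each stage, $G'$ is the product of $G$ and the remaining gradients, whose widths are still fixed. Summing over $J$, we obtain
$$\limsup_{\eta_n\to0}\cdots\limsup_{\eta_1\to0}\int G\prod_{j=1}^n(1+|\nabla\phi_j|)\,d\mu_0\le\sum_J8^{|J|}\int G\,d\mu_{|J|}.$$
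Choose $\eta_n$ sufficiently small, then $\eta_{n-1}$ sufficiently small, and so on down to $\eta_1$. Then the integral on the left is at most the right side plus $1$. By (\ref{near}), condition 3 holds.

Finally, $Z_j\cap W_{j+1}=Z_{j+1}$. By compactness, as we choose the widths in this order, we can also require that
$$N_{\eta_j}(Z_j)\cap W_{j+1}\subset\{\phi_{j+1}=1\},\qquad1\le j\le n.$$
For $j=n$, this means that the left side is empty. We also have $W_1=Z_1\subset\{\phi_1=1\}$. On $O_j$ we have $\phi_j>0$ and $\phi_{j+1}<1$, so $O_j$ misses $W_{j+1}$ for $0\le j\le n$. Therefore the components of $O_j$ are small, which is condition 1. This proves the cutting lemma, and with it Theorems \ref{main} and \ref{iso}. \qed

\section{Open problems}

Rescaled hyperbolic metrics show that the constant in Theorem \ref{main} must grow at least like $(\log V)^n$. We have not closed the gap between this rate and $V^\alpha$. The loss occurs when we pass to the scale $s$ in order to find doubling.

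\begin{ques}
If $v(x,1)\le V$ for all $x$ and $V\ge2$, is $\omega(M)^n\le C_n(\log V)^n\Vol(M,g)$?
\end{ques}

A bound for simplicial volume in terms of ordinary scalar curvature has recently been announced in \cite{O}. A lower bound for scalar curvature does not control the volumes of unit balls, so our theorems do not answer the following question.

\begin{ques}
If the scalar curvature of $(M^n,g)$ is at least $-1$, is $\omega(M)^n\le C_n\Vol(M,g)$?
\end{ques}

\end{document}
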